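\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\supp}{\operatorname{supp}}
\begin{document}

\title[Divergence of eigenfunction expansions]
{Almost everywhere divergence of eigenfunction expansions on hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every closed hyperbolic manifold of dimension at least three there is a
continuous function whose expansion in Laplace eigenfunctions diverges almost
everywhere. The same holds on every closed locally symmetric space of
noncompact type other than a surface. The $L^2$ maximal inequality for the
partial sums fails on every closed manifold with a hyperbolic closed geodesic,
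in particular whenever the sectional curvature is negative.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about Luzin's problem for the Laplace operator: does the
eigenfunction expansion of a square integrable function converge almost
everywhere? On the circle it does, by Carleson's theorem \cite{Car}. We show
that on hyperbolic manifolds of dimension at least three it need not, even if
the function is continuous.

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$, and
let $\{\phi_j\}$ be an orthonormal basis of $L^2(M)$ with
$-\Delta\phi_j=\mu_j\phi_j$. Put
\[
S_\mu f=\sum_{\mu_j\le\mu}\langle f,\phi_j\rangle\phi_j,
\qquad S_*f=\sup_\mu|S_\mu f|.
\]
These operators do not depend on the choice of basis. Our main result is the
following.

\begin{theorem}\label{main}
Let $M$ be a closed hyperbolic manifold, or more generally a closed locally
symmetric space of noncompact type, of dimension $d\ge3$. Then there is
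$f\in C(M)$ such that
\[
\limsup_{\mu\to\infty}|S_\mu f(x)|=\infty\qquad\text{for a.e. }x\in M.
\]
The functions with this property form a residual subset of $C(M)$.
\end{theorem}

Part of the argument needs neither symmetry nor $d\ge3$. A closed geodesic is
called hyperbolic if its linearized Poincar\'e map has no eigenvalue of modulus
one. In the Appendix we prove:

\begin{theorem}\label{second}
If $M$ has a hyperbolic closed geodesic, then $S_*$ is not bounded on $L^2(M)$.
\end{theorem}

\noindent\textit{Remark.} Theorem \ref{second} applies to all closed manifolds
of negative sectional curvature, to all metrics on a closed surface of negative
Euler characteristic \cite{Kat,LS}, and to a $C^2$-open and dense set of smooth
metrics on any closed manifold of dimension at least two \cite{Con}.
\medskip

Our starting point is Kiselev's paper \cite{Kis}, which derives maximal
inequalities for truncated integral operators from norm estimates alone. The
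method works when the exponent of the domain is smaller than that of the
target, and took its final form in \cite{CK}. For orthogonal series it leaves
out the corner $\ell^2\to L^2$. As is pointed out in \cite{Kis}, the answer at
this corner depends on the system and on the order of summation: compare
Carleson's theorem with Menshov's divergent orthogonal series (see \cite{KS})
and with Fefferman's example for rectangular sums \cite{Fef}.

For Laplace eigenfunctions in their natural order the question is classical;
see the survey \cite{AIN}. The Menshov--Rademacher theorem and Weyl's law give
a.e.\ convergence when $\log(2-\Delta)f\in L^2$; see Meaney \cite{Mea}, and
\cite{CDY} for general self-adjoint operators. The classical negative results
concern a.e.\ divergence in $L^p$ for $p<2$ and divergence in norm for $p\ne2$
\cite{MN,KST}. To our knowledge, the $L^2$ problem had not been decided for any
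closed manifold of constant curvature with $d\ge2$. In Theorems \ref{main} and
\ref{second} the metric is given and is not perturbed, and no information about
individual eigenvalues or eigenfunctions is used. We do not settle the question
of a.e.\ convergence on flat tori, round spheres or hyperbolic surfaces.

Here is the idea. Near a long geodesic segment, waves of high frequency obey a
Schr\"odinger equation whose time is the arclength $t$. In a hyperbolic
direction this is the free equation at time $e^{2t}$, so all time scales of the
free equation carry equal weight. We construct $N$ free solutions which, on
each of $N$ long intervals of $t$, form a geometric progression up to sign.
Between consecutive intervals exactly one solution changes its sign. These
signs cancel the sign of the Hilbert kernel and produce a factor $\log N$, as
in Menshov's example. A second hyperbolic direction is then used to make the
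amplitude independent of $t$.

Several ingredients are borrowed. The reduction to a Schr\"odinger equation is
the method of Gaussian beams \cite{Ral}, and the final randomization follows
Stein \cite{Ste}. Lemma \ref{chain} was suggested by the Walsh-quantized
baker's map, which takes the Fourier transform of one digit at a time
\cite{AN}, and by the comb states of \cite{GKP}. Lemma \ref{level} is in the
spirit of Falconer's sets with prescribed projections \cite{Fal}.

\section{Proof of the main result}

Functions are complex valued, the Fourier transform is unitary, and
$D=-i\partial$. The main large parameter is an integer $N$. Positive constants
called $c$ and $C$ never depend on $N$ or on parameters chosen after it. The
symbols $O$, $o$, $\lesssim$, $\asymp$ refer to the limit being taken at the
moment, and their constants may depend on everything fixed earlier.

\subsection{The model operator along a geodesic}

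Let $K(t)$ be a smooth real symmetric $m\times m$ matrix, and let $U(t)$,
$U(0)=I$, be the propagator of
\begin{equation}\label{schr}
i\partial_tu=\tfrac12\bigl(-\Delta_y+\langle K(t)y,y\rangle\bigr)u,
\qquad y\in\R^m .
\end{equation}
It is a metaplectic operator associated with the flow of $y''+Ky=0$. In
particular it is unitary and acts smoothly on the Schwartz space
\cite[Ch.~4]{Fol}. By a \emph{solution} we mean $u(t)=U(t)u(0)$ with $u(0)$
Schwartz. On $L^2(\R^{1+m})$ consider the self-adjoint operator
\[
P=U(t)D_tU(t)^{-1}=D_t+\tfrac12\bigl(-\Delta_y+\langle K(t)y,y\rangle\bigr),
\]
whose spectrum is absolutely continuous. Put $\Pi_E=\one_{(-\infty,E]}(P)$, and
$\Pi^*_\cE F=\max_{E\in\cE}|\Pi_EF|$ for a finite set $\cE$. If $u$ is a
solution and $a\in L^2(\R)$, then
\begin{equation}\label{proj}
\Pi_E\bigl(a(t)u(t,y)\bigr)=\bigl(\one_{(-\infty,E]}(D)a\bigr)(t)\,u(t,y).
\end{equation}

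Now let $m=d-1$. Let $\gamma$ be a nonperiodic unit speed geodesic in any
closed manifold $M$, let $e_1,\dots,e_m$ be a parallel orthonormal frame normal
to $\gamma$, and let $y''+K(t)y=0$ be the Jacobi equation in this frame. Put
\[
\Phi_\lambda(t,y)=\exp_{\gamma(t)}\Bigl(\lambda^{-1/2}\sum y_je_j(t)\Bigr),
\qquad
J_\lambda F(x)=\lambda^{m/4}\sum_{\Phi_\lambda(t,y)=x}e^{i\lambda t}F(t,y).
\]
Two branches of $\gamma$ are never tangent, so $\gamma$ has finitely many
double points on a compact interval $I$. Hence, as $\lambda\to\infty$:
\begin{itemize}
\item[$(*)$] On the tube $I\times\{|y|\le\lambda^{1/4}\}$ the map
$\Phi_\lambda$ is a local diffeomorphism of bounded multiplicity, with Jacobian
$(1+o(1))\lambda^{-m/2}$. If two points of the tube have the same image, their
$t$-coordinates are within $o(1)$ of a fixed finite set.
\end{itemize}

\begin{lemma}\label{transfer}
Let $F\in C_c^\infty(\R^d)$ and $E\in\R$. As $\lambda\to\infty$, we have
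$\|J_\lambda F\|_2\to\|F\|_2$ and
\[
\lambda^{-m/4}e^{-i\lambda t}\,
(S_{\lambda^2+2\lambda E}J_\lambda F)\circ\Phi_\lambda\longrightarrow\Pi_EF
\quad\text{in measure on compact sets.}
\]
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the space of Schwartz functions with compact support in
$t$. Extend $J_\lambda$ to $\mathcal D$ by first multiplying by
$\beta(\lambda^{-1/4}y)$, where $\beta\in C_c^\infty(\{|y|<1\})$ equals $1$
near $0$. By $(*)$, every $H\in\mathcal D$ satisfies
$\|J_\lambda H\|_2\to\|H\|_2$, and
$\lambda^{-m/4}e^{-i\lambda t}(J_\lambda H)\circ\Phi_\lambda\to H$ in measure
on compact sets.

In Fermi coordinates $(t,z)$, $z=\lambda^{-1/2}y$, we have
\[
g^{tt}=1+\langle K(t)z,z\rangle+O(|z|^3),\quad g^{tj}=O(|z|^2),\quad
g^{ij}=\delta_{ij}+O(|z|^2),
\]
and the first order coefficients of $\Delta$ are $O(|z|)$. So the operator
$P_\lambda=(-\Delta-\lambda^2)/2\lambda$ satisfies
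$\|P_\lambda J_\lambda H-J_\lambda PH\|_2=O(\lambda^{-1/2})$, uniformly on
bounded subsets of $\mathcal D$. For bounded $r$ the functions
$e^{-irP}F(t)=U(t)U(t-r)^{-1}F(t-r)$ form such a subset. Duhamel's formula
gives
\begin{equation}\label{duh}
\|e^{-irP_\lambda}J_\lambda F-J_\lambda e^{-irP}F\|_2\to0
\quad\text{locally uniformly in }r.
\end{equation}
By polarization,
$\langle e^{-irP_\lambda}J_\lambda F,J_\lambda F\rangle\to
\langle e^{-irP}F,F\rangle$. Thus the spectral measure of $J_\lambda F$ for
$P_\lambda$ converges weakly to the spectral measure $\nu$ of $F$ for $P$,
which has no atoms.

Given $\eps>0$, choose $\psi$ with $\widehat\psi\in C_c^\infty$ and
$\|\psi-\one_{(-\infty,E]}\|_{L^2(\nu)}<\eps$. Then $H=\psi(P)F$ belongs to
$\mathcal D$, and $\|H-\Pi_EF\|_2<\eps$. By \eqref{duh},
$\|\psi(P_\lambda)J_\lambda F-J_\lambda H\|_2\to0$. Since
$S_{\lambda^2+2\lambda E}=\one_{(-\infty,E]}(P_\lambda)$, weak convergence of
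the spectral measures gives
\[
\limsup_{\lambda\to\infty}
\|S_{\lambda^2+2\lambda E}J_\lambda F-J_\lambda H\|_2\le\eps .
\]
Pull this back to a compact set using $(*)$, and let $\eps\to0$.
\end{proof}

\subsection{Changing one sign}

A single Fourier transform can change the sign of one term of a geometric
progression.

\begin{lemma}\label{flip}
Let $1\le j\le N$ and $\eps>0$. There are unit vectors
$A,A^\sharp\in L^2(\R)$, smooth and with supports equal to compact intervals in
$(0,\infty)$, and real smooth functions $\varphi,\varphi^\sharp$ on
$(0,\infty)$, such that
\[
\bigl\|(Ae^{in\varphi})^\wedge-(-1)^{\delta_{nj}}A^\sharp
e^{in\varphi^\sharp}\bigr\|_2<\eps,\qquad n=1,\dots,N.
\]
Moreover $\|A\|_\infty^2|\supp A|$ and
$\|A^\sharp\|_\infty^2|\supp A^\sharp|$ are at most $(1+1/N)^3$.
\end{lemma}

\begin{proof}
Take a smooth $\chi\ge0$ with support $[1,1+1/N]$, $\|\chi\|_2=1$ and
$\chi^2\le N+1$. Put $\chi^\sharp(z)=z^{-1}\chi(1/z)$, so that
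$\|\chi^\sharp\|_2=1$. As $\tau\to+\infty$,
\begin{equation}\label{stat}
(\chi(x)x^{i\tau})^\wedge(\xi)
=e^{i(\tau\log\tau-\tau-\pi/4)}\,\xi^{-i\tau}\,
\tau^{-1/2}\chi^\sharp(\xi/\tau)+o(1)\quad\text{in }L^2(\R).
\end{equation}
Indeed, stationary phase gives \eqref{stat} on the support of the main term.
The rest is negligible, because the left side and the main term both have norm
one.

Let $h_n(\delta)=(1+\delta n)\log(1+\delta n)$. These analytic functions of
$\delta>0$ are linearly independent, since $h_n''=n^2/(1+\delta n)$. So for all
but countably many $\delta$ the numbers $h_1(\delta),\dots,h_N(\delta)$ are
independent over $\mathbb Q$. Fix such a $\delta$, so small that the unitary
dilations of $\chi^\sharp$ by the factors $1+\delta n$ are within $\eps/2$ of
$\chi^\sharp$. By Kronecker's theorem there is a sequence $R\to\infty$ along
which $e^{iRh_n(\delta)}\to(-1)^{\delta_{nj}}$ for every $n\le N$. For
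$\tau=R(1+\delta n)$,
\[
\tau\log\tau-\tau=Rh_n(\delta)+(1+\delta n)(R\log R-R).
\]
By \eqref{stat}, for a large $R$ in this sequence we may take
\begin{align*}
A&=\chi(x)x^{iR},&\varphi&=R\delta\log x,\\
A^\sharp&=e^{i(R\log R-R-\pi/4)}\xi^{-iR}R^{-1/2}\chi^\sharp(\xi/R),&
\varphi^\sharp&=R\delta(\log R-1-\log\xi).
\end{align*}
The last assertion follows from the choice of $\chi$.
\end{proof}

\subsection{Changing the signs one after another}

We now make the free evolution $V(s)=e^{-isD^2/2}$ on the line perform these
Fourier transforms in turn. For a large integer $b$ and $1\le k,n\le N$, put
\[
B=b^{2N},\qquad
\Sigma_k=\{s:\ B^{2k-2/5}\le|s|\le B^{2k-1/5}\},\qquad
\sigma_{k,n}=\begin{cases}-1,&n<k,\\ \ \ 1,&n\ge k.\end{cases}
\]

\begin{lemma}\label{chain}
Fix $N\ge2$ and $\eps>0$, and let $b\to\infty$. There are Schwartz functions
$v_1,\dots,v_N$ with $\|v_n\|_2=1+o(1)$, numbers $\rho_k>0$ with
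$\rho_{k+1}/\rho_k\asymp b^{-2(k+1)}$, and sets $\Sigma_k'\subset\Sigma_k$ with
$\int_{\Sigma_k\setminus\Sigma_k'}ds/|s|=o(1)$, with the following property.
There are measurable functions $Z(s,x)$ and $\varphi(s,x)$, the second one
real, such that for all $s\in\Sigma_k'$
\begin{gather}
\|V(s)v_n-\sigma_{k,n}Z(s)e^{in\varphi(s)}\|_2\le\eps,
\qquad n=1,\dots,N,\label{gp}\\
\|Z(s)\|_2=1+o(1),\qquad |Z(s)|^2\le\rho_k,\qquad
|\supp Z(s)|\le30/\rho_k.\label{flat}
\end{gather}
\end{lemma}

\begin{proof}
Put $\delta_{k,j}=2\pi b^{-j-1}$ for $j<k$ and $\delta_{k,j}=b^j/B$ for $j>k$.
For $\zeta=(\zeta_j)_{j\ne k}$ in the lattice $\prod_{j\ne k}\delta_{k,j}\Z$,
write
\[
\xi=\sum_{j<k}B^{-j}\zeta_j,\qquad X=\sum_{j>k}B^j\zeta_j .
\]
For an $N$-tuple $h=(h_1,\dots,h_N)$ of Schwartz functions define
\begin{equation}\label{T}
T_k^sh(x)=\alpha_k\sum_\zeta e^{i(\xi x-s\xi^2/2)}\,
h_k\Bigl(\frac{x-X-s\xi}{B^k}\Bigr)\prod_{j\ne k}h_j(\zeta_j),
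\end{equation}
where $\alpha_k^2=B^{-k}\prod_{j\ne k}\delta_{k,j}$. Note that
\begin{equation}\label{alpha}
\alpha_{k+1}^2=2\pi b^{-2(k+1)}\alpha_k^2 .
\end{equation}
Suppose that $\max|\zeta_j|\le2\sqrt b$. If $i$ is the largest index above $k$
with $\zeta_i\ne0$, then the $i$th term dominates $X$. If $j$ is the smallest
index below $k$ with $\zeta_j\ne0$, then the $j$th term dominates $\xi$. Thus,
whenever these indices exist,
\begin{equation}\label{digits}
|X|\asymp B^i|\zeta_i|\ge b^iB^{i-1},\qquad
|\xi|\asymp B^{-j}|\zeta_j|\ge B^{-j-1/2}.
\end{equation}
We establish four properties of the sums \eqref{T}.

\smallskip
(a) \emph{$\|T_k^0h\|_2=\prod\|h_j\|_2+o(1)$, uniformly for $h_j$ in bounded
sets of the Schwartz space.}

The terms with $\max|\zeta_j|>\sqrt b$ are negligible by rapid decay. On the
remaining terms the map $\zeta\mapsto(X,\xi)$ is injective, by \eqref{digits}
applied to differences. Also
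\[
B^{-k}X\in b^{k+1}\Z,\qquad B^k\xi\in2\pi Bb^{-k}\Z .
\]
After dilation by $B^k$, the terms are therefore multiples of distinct
time-frequency shifts of $h_k$ along a lattice both of whose steps tend to
infinity. By Schur's test the Gram matrix of these shifts is
$\|h_k\|_2^2I+o(1)$ in operator norm. The sum of the squared moduli of the
coefficients is a Riemann sum for $\prod_{j\ne k}\|h_j\|_2^2$ with mesh tending
to zero.

\smallskip
(b) \emph{If $k<N$ and $h'$ is obtained from $h$ by replacing $h_k$ with
$\widehat{h_k}$, then $\|T_{k+1}^0h'-T_k^0h\|_2\to0$.}

In $T^0_{k+1}h'$ sum over $\zeta_k$ by Poisson's formula:
\[
\sum_{\zeta_k\in2\pi b^{-k-1}\Z}\widehat{h_k}(\zeta_k)e^{i\zeta_kx/B^k}
=\frac{b^{k+1}}{\sqrt{2\pi}}\sum_{X\in b^{k+1}B^k\Z}
h_k\Bigl(\frac{x-X}{B^k}\Bigr).
\]
Given $\zeta_{k+2},\dots,\zeta_N$, each $X$ on the right equals
$\sum_{j>k}B^j\zeta_j$ for exactly one $\zeta_{k+1}\in\delta_{k,k+1}\Z$. By
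\eqref{alpha}, $T_{k+1}^0h'$ is therefore the sum $T_k^0h$ with
$h_{k+1}(\zeta_{k+1})$ replaced by $h_{k+1}(\zeta_{k+1}+z/B)$, where
$z=(x-X)/B^k$. Expand in powers of $z/B$ up to order $r$. The term of order $l$
is
\[
\frac{B^{-l}}{l!}\,T_k^0(h_1,\dots,z^lh_k,h_{k+1}^{(l)},\dots,h_N),
\]
which tends to zero for $l\ge1$ by (a). In each summand the remainder is at
most $\alpha_kB^{-r-1}$ times a fixed rapidly decreasing function of
$(z,\zeta)$. By the triangle inequality its total norm is $O(B^{N-r-1})$. Take
$r=N$.

\smallskip
(c) \emph{$\|V(s)T_k^0h-T_k^sh\|_2\to0$, and hence
$\|T_k^sh\|_2\to\prod\|h_j\|_2$, uniformly for $s\in\Sigma_k$.}

By Galilean invariance,
$T_k^sh=V(s)T_k^0(h_1,\dots,V(-sB^{-2k})h_k,\dots,h_N)$. Since
$|s|B^{-2k}\le B^{-1/5}$, the claim follows from (a).

\smallskip
(d) \emph{If all $h_j$ are supported in a fixed interval $[-R,R]$, then the
terms of \eqref{T} have disjoint supports for all $s\in\Sigma_k$ outside a set
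of $ds/|s|$-measure $O(b^{-1}\log b)$.}

If two terms overlap, the difference $\zeta\ne0$ of their indices satisfies
\begin{equation}\label{coll}
\max|\zeta_j|\le2R,\qquad |X+s\xi|\le2RB^k .
\end{equation}
Let $i$ and $j$ be as in \eqref{digits}. If $i$ exists, then
$|X|\gtrsim b^{k+1}B^k$. If $j$ exists, then
\[
|s\xi|\gtrsim B^{2k-j-9/10}\ge B^{k+1/10}.
\]
So \eqref{coll} forces both to exist. Write $i=k+p$. From
$|s\xi|\lesssim|X|\lesssim B^{k+p}$ we get $j\ge k-p$ for large $b$. For a
given $p$, the number of possible $\xi$ is thus
\[
\lesssim\prod_{l=\max(1,k-p)}^{k-1}b^{l+1}\le b^{pk}.
\]
For given $X$ and $\xi$, the set of $s$ satisfying \eqref{coll} has
$ds/|s|$-measure $O(B^k/|X|)$. By \eqref{digits}, the sum of $B^k/|X|$ over all
$X$ with top index $k+p$ is
\[
\lesssim\frac{B^k\log b}{b^{k+p}B^{k+p-1}}\prod_{l=k+1}^{k+p-1}\frac B{b^l}
\le b^{-p(k+1)}\log b .
\]
The exceptional set has measure $\lesssim\sum_{p\ge1}b^{-p}\log b$, which
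proves (d).

\smallskip
For each $j$ take $A_j,\varphi_j,A_j^\sharp,\varphi_j^\sharp$ from Lemma
\ref{flip}, with $\eps/2N$ in place of $\eps$. Put
\[
w_{j,n}=A_je^{in\varphi_j},\qquad v_n=T_1^0(w_{1,n},\dots,w_{N,n}).
\]
By (b) and (c), uniformly for $s\in\Sigma_k$,
\[
V(s)v_n=T_k^s(\widehat{w_{1,n}},\dots,\widehat{w_{k-1,n}},
w_{k,n},\dots,w_{N,n})+o(1).
\]
Replace the Fourier transforms one at a time, using Lemma \ref{flip} and (c).
For large $b$ we find that $V(s)v_n$ is within $\eps$ of
\begin{equation}\label{approx}
\sigma_{k,n}\,T_k^s\bigl(A_1^\sharp e^{in\varphi_1^\sharp},\dots,
A_{k-1}^\sharp e^{in\varphi_{k-1}^\sharp},
A_ke^{in\varphi_k},\dots,A_Ne^{in\varphi_N}\bigr).
\end{equation}
Let $\Sigma_k'$ be the set of good times from (d), and let
$Z(s)=T_k^s(A_1^\sharp,\dots,A_{k-1}^\sharp,A_k,\dots,A_N)$. For
$s\in\Sigma_k'$ at most one term of \eqref{approx} is nonzero at each $x$, and
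it is the same term for all $n$. So \eqref{approx} equals
$\sigma_{k,n}Ze^{in\varphi}$, where $\varphi$ is the sum of the $N$ phases in
that term. This proves \eqref{gp}.

Let $\rho_k$ be $\alpha_k^2$ times the product of the squared sup norms of the
$N$ profiles of $Z$. Then $|Z|^2\le\rho_k$, and \eqref{alpha} gives
$\rho_{k+1}/\rho_k\asymp b^{-2(k+1)}$. Counting the terms, $|\supp Z(s)|$ is at
most $(1+o(1))\alpha_k^{-2}$ times the product of the lengths of the supports
of the profiles. By Lemma \ref{flip} this is at most $(e^3+o(1))/\rho_k$. The
statements about norms follow from (a) and (c).
\end{proof}

\subsection{Large partial sums}

Fix $a\in C_c^\infty((-\frac15,-\frac1{10}))$ with $a\ge0$ and $\int a=1$. Put
$a_\omega=\one_{(-\infty,\omega]}(D)a$ and $\mathcal W=N^{-1}\Z\cap[-4,4]$. We
claim that for large $N$, all real $\varphi$, $1\le k\le N$ and
$\tau\in[k-\frac15,k-\frac1{10}]$,
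\begin{equation}\label{hilbert}
\max_{\omega\in\mathcal W}\Bigl|\sum_{n=1}^N\sigma_{k,n}e^{in\varphi}
a_\omega(\tau-n)\Bigr|\ge c\log N .
\end{equation}
Indeed, $|\widehat a|\ge c$ on $[-4,4]$, and integration by parts gives
\[
\Bigl|a_\omega(r)-\frac{\widehat a(\omega)e^{i\omega r}}{i\sqrt{2\pi}\,r}\Bigr|
\le\frac C{r^2}.
\]
Choose $\omega\in\mathcal W$ within $1/N$ of $\varphi$ modulo $2\pi$. Then
$|e^{i(n-k)(\varphi-\omega)}-1|\le|n-k|/N$. Also $|\tau-n|\ge1/10$ and
$\sigma_{k,n}/(\tau-n)=-1/|\tau-n|$. So the sum in \eqref{hilbert} has modulus
at least $c\sum_n|\tau-n|^{-1}-C$, which proves the claim.

From now on we use Lemma \ref{chain} with $\eps=N^{-2}$, and write
\[
L=\log B,\quad I_k=[L(k-\tfrac15),L(k-\tfrac1{10})],\quad
I=\bigcup_{k=1}^NI_k,\quad \cE=L^{-1}\mathcal W.
\]
Put $\rho(t)=\sqrt2\,e^t\rho_k$ for $t\in I_k$. Note that $|I|=NL/10$ and that
$\cE$ has at most $9N$ elements.

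\begin{lemma}\label{oned}
Let $m=1$ and $K=-1$. Let $N$ be large, and let $b$ be large depending on $N$.
There are a function $F_1$ supported in $I\times\R$ and a set
$\Omega_1\subset I\times\R$ such that
\[
|F_1(t,y)|^2\le C\rho(t),\qquad\|F_1(t,\cdot)\|_2\le C,\qquad
\iint_{\Omega_1}\rho(t)\,dt\,dy\ge cNL,
\]
and $\Pi_\cE^*F_1\ge c\rho(t)^{1/2}\log N$ on $\Omega_1$.
\end{lemma}

\begin{proof}
Direct differentiation shows that
\[
u_n(t,y)=(\sqrt2e^t)^{1/2}e^{-iy^2/2}\,(V(e^{2t})v_n)(\sqrt2e^ty)
\]
solves \eqref{schr}. Let $I'$ be the set of $t\in I$ with
$e^{2t}\in\bigcup\Sigma_k'$, so that $|I\setminus I'|=o(1)$. Transport $Z$ by
the same unitary map and $\varphi$ by the same change of variables, keeping
their names. For $t\in I'\cap I_k$, \eqref{gp} and \eqref{flat} then hold with
$u_n(t)$ and $\rho(t)$ in place of $V(s)v_n$ and $\rho_k$.

Let
\begin{equation}\label{F0}
F_0=\sum_{n=1}^Na(t/L-n)u_n,\quad\text{so that}\quad
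\Pi_{\omega/L}F_0=\sum_{n=1}^Na_\omega(t/L-n)u_n
\end{equation}
by \eqref{proj}. Put $F_1=a(t/L-k)Ze^{ik\varphi}$ for $t\in I'\cap I_k$, and
$F_1=0$ for $t\notin I'$. The upper bounds for $F_1$ follow from \eqref{flat},
and $\|F_1-F_0\|_2\le C\eps(NL)^{1/2}$ for large $b$. On
$(I'\cap I_k)\times\R$ define
\[
R=\max_{\omega\in\mathcal W}\Bigl|\Pi_{\omega/L}F_1
-Z\sum_n\sigma_{k,n}e^{in\varphi}a_\omega(t/L-n)\Bigr|.
\]
As $|a_\omega|\le C$, each of the functions under the maximum has norm at most
$CN\eps(NL)^{1/2}$ in $L^2(I'\times\R)$. Hence
$\iint R^2\le CN^4\eps^2L=CL$.

For $t\in I'$, \eqref{flat} shows that the set where $|Z|^2<\rho(t)/120$
contributes at most $1/4$ to $\|Z(t)\|_2^2$. Its complement thus has measure at
least $1/(2\rho(t))$. Let $\Omega_1$ be the part of $I'\times\R$ where
$|Z|^2\ge\rho/120$ and $R^2\le\rho$. Then
$\iint_{\Omega_1}\rho\ge|I'|/2-CL\ge cNL$. By \eqref{hilbert},
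$\Pi^*_\cE F_1\ge(c\log N-1)\rho^{1/2}$ on $\Omega_1$.
\end{proof}

\subsection{Levelling the amplitude}

Lemma \ref{oned} already rules out a strong type inequality for the model.
Divergence almost everywhere needs more, because $\rho(t)$ varies far too much.
We cancel this variation with a solution in another variable.

\begin{lemma}\label{level}
Let $m=1$ and $K=-\kappa^2$, $\kappa>0$. Let $t_1,\dots,t_l\in\R$ and
$c_1,\dots,c_l>0$. Suppose that a function $\psi$ on a bounded set $I$
satisfies
\[
C_0^{-1}\psi(t)\le\max_jc_je^{-\kappa|t-t_j|}
\le\sum_jc_je^{-\kappa|t-t_j|}\le C_0\psi(t).
\]
Then there are $\Lambda>0$ and a random solution $v$ such that for $t\in I$
\[
\E\|v(t)\|_2^2=1,\qquad
\E\|v(t)\|_4^4\le C\frac{\psi(t)}\Lambda,\qquad
\E\Bigl|\Bigl\{y:|v(t,y)|^2\ge c\frac{\psi(t)}\Lambda\Bigr\}\Bigr|
\ge c\frac\Lambda{\psi(t)} .
\]
The constants depend only on $C_0$. The conclusion also holds, with absolute
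constants, for $\kappa=0$ and $\psi=1$.
\end{lemma}

\begin{proof}
For $\kappa=0$ use the evolution of a normalized Gaussian of very large width
$\Lambda$. Let $\kappa>0$. Take a large integer $Q$ and put
\[
\Lambda=Q^l,\qquad \ell_j=Q^{l+1-j}/c_j,\qquad
w_j(t)=\ell_je^{\kappa|t-t_j|}.
\]
As $Q\to\infty$, the ratios $w_j/w_{j+1}$ and the function $w_l$ tend to
infinity uniformly on $I$.

Form a tree whose root is at level $1$. A vertex at level $j<l$ has $Q$
children, and a vertex at level $l$ has $Q^2$ children, which are the leaves.
There are $Q^{j-1}$ vertices at level $j\le l$, and $Q^{l+1}$ leaves. To each
edge from level $j$ to level $j+1$ attach the function
\[
\ell_j\bigl(\alpha e^{\kappa(t-t_j)}+\beta e^{-\kappa(t-t_j)}\bigr),
\]
where all the variables $\alpha,\beta$ are independent and uniform on $[-1,1]$.
At time $t$ this random variable is at most $2w_j(t)$ in modulus and has
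density at most $1/(2w_j(t))$. For a leaf $\nu$ let $q_\nu$ be the sum of these
functions along the path from the root. Fix a solution $u$ of norm one. Since
$q_\nu''=\kappa^2q_\nu$, the functions
\[
u_\nu(t,y)=e^{i(q_\nu'y-q_\nu q_\nu'/2)}u(t,y-q_\nu(t))
\]
are solutions too. Put $\Psi=Q^{-l-1}\sum_\nu|u_\nu|^2$ and fix $t\in I$.

The pairs of leaves whose last common ancestor is at level $j$ make up a
proportion at most $Q^{1-j}$ of all pairs. For such a pair
$\E\int|u_\nu|^2|u_{\nu'}|^2dy\le1/(2w_j)$. Hence, for large $Q$,
\begin{equation}\label{second-moment}
\E\int\Psi^2dy\le\sum_j\frac{Q^{1-j}}{2w_j}+Q^{-l-1}\|u(t)\|_4^4
\le C_0\frac{\psi(t)}\Lambda .
\end{equation}
Next let $j$ maximize $c_je^{-\kappa|t-t_j|}$. For the leaves below one vertex
at level $j$, the points $q_\nu(t)$ lie within $3w_j$ of a common point. So at
least half of the mass of $\Psi$ lies in $Q^{j-1}$ intervals of length $8w_j$,
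whose total length is at most $8C_0\Lambda/\psi(t)$. It follows that the set
$\mathcal A=\{y:\Psi\ge\psi(t)/(32C_0\Lambda)\}$ satisfies
$\int_{\mathcal A}\Psi\ge1/4$. By \eqref{second-moment} and the Cauchy--Schwarz
inequality, $\E|\mathcal A|\ge\Lambda/(16C_0\psi(t))$.

Finally let $v=Q^{-(l+1)/2}\sum\eta_\nu u_\nu$, with independent standard
complex Gaussians $\eta_\nu$. Given the $q_\nu$, the value $v(t,y)$ is a
complex Gaussian of variance $\Psi(t,y)$. Its fourth absolute moment is
$2\Psi^2$, and $|v|^2\ge\Psi$ with probability $1/e$. The three estimates
follow.
\end{proof}

\begin{lemma}\label{model}
Let $m\ge2$ and $K=-\operatorname{diag}(1,1,\kappa_3^2,\dots,\kappa_m^2)$, with
constants $\kappa_j\ge0$. For every large $N$ there are
$F\in C_c^\infty(\R^{1+m})$, a set $\cE$ of at most $9N$ numbers, and a compact
set $\Omega$ of positive measure such that
\[
\|F\|_2^2+\|F\|_4^4\le C|\Omega|,\qquad
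\Pi_\cE^*F\ge c_0\log N\ \text{ on }\Omega .
\]
The constants $C$ and $c_0>0$ depend only on $K$.
\end{lemma}

\begin{proof}
In the variable $y_1$ use Lemma \ref{oned}. In the variable $y_2$ apply Lemma
\ref{level} with $\kappa=1$ and $\psi=1/\rho$, taking for $t_k$ the left
endpoint of $I_k$ and $c_k=\psi(t_k)$. Let us check the hypothesis at
$t\in I_k$. The term $c_je^{-|t-t_j|}$ equals $\psi(t)$ if $j=k$, and equals
$\psi(t)\rho_k/\rho_j=o(\psi(t))$ if $j<k$. Since
$c_{i+1}/c_i\asymp b^{2(i+1)}/B\le1$, for $j>k$ this term is
$O(c_kB^{-9/10})$, whereas $\psi(t)\ge c_kB^{-1/10}$. So $C_0=2$ will do when
$b$ is large.

In each variable $y_j$, $j\ge3$, apply Lemma \ref{level} with $\psi=1$. If
$\kappa_j>0$, take all the integers in $[0,NL+1]$ as the points $t_i$, with
$c_i=1$. Then $C_0$ depends only on $\kappa_j$.

We obtain independent random solutions $v^{(j)}$ and numbers $\Lambda_j$,
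$2\le j\le m$. Put $\Lambda=\prod\Lambda_j$ and
\[
F(t,y)=\Lambda^{1/2}F_1(t,y_1)\prod_{j\ge2}v^{(j)}(t,y_j).
\]
Since $U(t)$ is a tensor product,
$\Pi_EF=\Lambda^{1/2}(\Pi_EF_1)\prod v^{(j)}$. Using
$\|F_1(t)\|_4^4\le C\rho(t)$, we get from Lemmas \ref{oned} and \ref{level}
\[
\E\bigl(\|F\|_2^2+\|F\|_4^4\bigr)\le C\Lambda NL,\qquad
\E|\{\Pi_\cE^*F\ge c\log N\}|\ge c\Lambda\iint_{\Omega_1}\rho\ge c\Lambda NL .
\]
Hence some realization satisfies
$\|F\|_2^2+\|F\|_4^4<C|\{\Pi_\cE^*F\ge c\log N\}|$. Approximate it in
$L^2\cap L^4$ by a function in $C_c^\infty$. Since $\cE$ is finite, the
inequality survives with $c/2$ in place of $c$. Take for $\Omega$ a large
compact subset of the level set.
\end{proof}

\subsection{Return to the manifold}

\begin{proof}[Proof of Theorem \ref{main}]
Write $M=\Gamma\backslash\widetilde M$, with covering map $\pi$, and let $G$ be
the isometry group of the symmetric space $\widetilde M$. Along a geodesic
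whose velocity $H$ lies in a Cartan subspace, the matrix $K$ is constant. Its
nonzero eigenvalues are the nonzero numbers $-\alpha(H)^2$, where $\alpha$ runs
over the positive restricted roots with their multiplicities \cite{Hel}. In
rank one, $d\ge3$ implies that some root has multiplicity at least two. In
higher rank we can choose $H$ at which two simple roots take the same positive
value. Rescaling the metric does not change $S_*$. So we may fix a geodesic in
$\widetilde M$ and a parallel frame for which $K$ is as in Lemma \ref{model}.
Let $\Phi_\lambda:\R^d\to\widetilde M$ be the corresponding diffeomorphism.

Choose $g\in\Gamma\backslash G$ at random according to the invariant
probability measure. Put $\Phi_{g,\lambda}=\pi\circ g\circ\Phi_\lambda$, and
let $J_{g,\lambda}$ be the associated operator. For $h\ge0$ on $\R^d$ and every
$x\in M$,
\begin{equation}\label{unfold}
\E\sum_{\Phi_{g,\lambda}(t,y)=x}h(t,y)
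=\frac1{|M|}\int_{\widetilde M}h\circ\Phi_\lambda^{-1}.
\end{equation}
Indeed, the left side unfolds to
$\int_Gh(\Phi_\lambda^{-1}(g^{-1}\tilde x))\,dg$, where $\pi(\tilde x)=x$. This
does not depend on $x$, and integration over $M$ gives its value.

The geodesic $\Phi_{g,\lambda}(\cdot,0)$ is almost surely nonperiodic. To see
this, note that a closed geodesic lifts into the minimum set of the
displacement function of a nontrivial element of $\Gamma$. The square of this
function is real analytic. It is not constant, because $\widetilde M$ has no
Euclidean factor \cite{Wol}. So the closed geodesics cover a null subset of
$M$.

Fix $0<\eps<1$, then a large $N$, and take $F,\cE,\Omega$ from Lemma
\ref{model}. The constants below depend neither on $\eps$ nor on $N$. Write
\[
\delta=\lambda^{-m/2}|\Omega|,\qquad \theta=\tfrac12c_0\log N,\qquad
S^\lambda f=\max_{E\in\cE}|S_{\lambda^2+2\lambda E}f| .
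\]
The Menshov--Rademacher inequality \cite{KS} says that the maximal partial sum
of $n$ orthogonal functions has $L^2$ norm at most $C\log(n+1)$ times the norm
of their sum. Thus
\begin{equation}\label{MR}
\|S^\lambda f\|_2\le C\theta\|f\|_2 .
\end{equation}

Let $f_g$ be $\lambda^{-m/4}J_{g,\lambda}F$, redefined as zero at the points
with more than one preimage in $\supp F$. By \eqref{unfold}, for large
$\lambda$ and all $x$,
\begin{equation}\label{moments}
\E|f_g(x)|^2+\E|f_g(x)|^4\le C\delta .
\end{equation}
For almost every $g$, $(*)$ shows that the redefinition changes the function by
$o(\delta^{1/2})$ in $L^2$ as $\lambda\to\infty$. By Lemma \ref{transfer} and
$(*)$, the set
\[
\Omega_g=\{x\in\Phi_{g,\lambda}(\Omega):\ S^\lambda f_g(x)>\theta\}
\]
then has measure $(1+o(1))\delta$. Let $p(x)$ be the probability that
$x\in\Omega_g$. Fatou's lemma gives $\int p\ge(1-o(1))\delta$, while
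\eqref{unfold} gives $p(x)\le(1+o(1))\delta/|M|$ uniformly in $x$. So we can
fix $\lambda$ such that $\delta\le1$ and $p\ge\delta/(2|M|)$ outside a set of
measure $\eps$.

Take $q=\lceil2|M|/(\eps\delta)\rceil$ independent samples $g_i$ and
independent standard complex Gaussians $\eta_i$, and let
$f=\sum_{i=1}^q\eta_if_{g_i}$. If $p(x)\ge\delta/(2|M|)$, then $x$ lies in some
$\Omega_{g_i}$ with probability at least $1-e^{-1/\eps}\ge1-\eps$. Suppose it
does, and condition on the $g_i$. One of the values
$S_{\lambda^2+2\lambda E}f(x)$ is then a complex Gaussian of variance at least
$\theta^2$. Its modulus is at most $\eps\theta$ with probability at most
$\eps^2$. Therefore
\[
\E|\{S^\lambda f\le\eps\theta\}|\le C\eps .
\]
On the other hand, by \eqref{moments},
\[
\E\|f\|_4^4=2\int_M\E\Bigl(\sum_i|f_{g_i}|^2\Bigr)^2
\le C(q\delta+q^2\delta^2)\le C\eps^{-2}.
\]
So $f'=f\one_{\{|f|>\eps^{-3}\}}$ satisfies $\E\|f'\|_2^2\le C\eps^4$, and
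\eqref{MR} gives $\E|\{S^\lambda f'>\eps\theta/2\}|\le C\eps^2$. For some
realization, the function $h=\eps^3(f-f')$ thus satisfies
\[
\|h\|_\infty\le1,\qquad|\{S^\lambda h\le\eps^4\theta/2\}|\le C\eps .
\]
Approximate $h$ in $L^2$ by continuous functions bounded by $1$. Since
$S^\lambda$ involves finitely many projections, the same bounds hold for a
continuous $h$, with $\theta/2$ in place of $\theta$ and a larger $C$. Now
$\eps$ was arbitrary, and $\theta\to\infty$ as $N\to\infty$. We have proved:
for every $R>0$ there is $h\in C(M)$ with
\begin{equation}\label{block}
\|h\|_\infty\le1/R,\qquad |\{S_*h\le R\}|<1/R .
\end{equation}

The set $\mathcal U_j=\{f\in C(M):|\{S_*f\le j\}|<1/j\}$ is open, because each
$S_\mu$ is continuous on $C(M)$. Finite sums of eigenfunctions are dense in
$C(M)$ and have bounded maximal functions. Adding to them the functions
\eqref{block}, we see that $\mathcal U_j$ is dense. Every $f$ in the residual
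set $\bigcap_j\mathcal U_j$ has $S_*f=\infty$ almost everywhere. Since the
spectrum is discrete, this is the assertion of the theorem.
\end{proof}

Besides real hyperbolic manifolds, Theorem \ref{main} covers the compact smooth
quotients of the complex ball of complex dimension at least two, the products
of two closed hyperbolic surfaces, and the compact smooth quotients of
$SL_n(\R)/SO(n)$ for $n\ge3$. The assumption $d\ge3$ was used only to supply
the variable $y_2$ in Lemma \ref{model}.

\section*{Appendix}

Here we prove Theorem \ref{second}. No levelling is needed, so one hyperbolic
direction suffices.

Let $\gamma$ be a hyperbolic closed geodesic of length $p$, and let $K(t)$ and
$\Pi_E$ correspond to it. Suppose that $\|S_*f\|_2\le C_*\|f\|_2$ for all $f$.
We first show that
\begin{equation}\label{strong}
\|\Pi_\cE^*F\|_2\le C_*\|F\|_2\qquad
\text{for all finite $\cE$ and all }F\in L^2(\R^d).
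\end{equation}
For the model of a nonperiodic geodesic, this inequality follows from Lemma
\ref{transfer}, property $(*)$, Fatou's lemma and the density of $C_c^\infty$.
The stable manifold of $\gamma$ contains a nonperiodic geodesic. Suitable time
shifts of it, with suitable frames, have matrices $K_i\to K$ locally uniformly.
By Duhamel's formula their propagators converge strongly to $U(t)$. Hence their
spectral projections converge strongly to $\Pi_E$, and \eqref{strong} follows.

The stable and the unstable Jacobi fields along $\gamma$ form complementary
Lagrangian subspaces. Let $Y_-(t)$ and $Y_+(t)$ be matrices whose columns are
bases of these subspaces, normalized by $Y_-^TY_+'-(Y_-')^TY_+=I$. Then
\[
Y_-(t+p)=OY_-(t)Q^{-1},\qquad Y_+(t+p)=OY_+(t)Q^T,
\]
where the orthogonal matrix $O$ is the holonomy and all eigenvalues of $Q$ have
modulus greater than one. The matrix $Y_-(t)$ is invertible except at isolated
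times. Where it is invertible, $\Theta=Y_-^{-1}Y_+$ is symmetric and
\begin{equation}\label{Theta}
\Theta'=Y_-^{-1}(Y_-^{-1})^T,\qquad\Theta(t+p)=Q\Theta(t)Q^T .
\end{equation}
At these times
\begin{equation}\label{lens}
(U(t)Wv)(y)=e^{i\vartheta(t,y)}|\det Y_-(t)|^{-1/2}
\bigl(e^{-i\langle\Theta(t)D,D\rangle/2}v\bigr)\bigl(Y_-(t)^{-1}y\bigr).
\end{equation}
Here $W$ is a fixed metaplectic operator, and $\vartheta$ equals
$\frac12\langle Y_-'Y_-^{-1}y,y\rangle$ plus a real function of $t$. Indeed,
for a suitable $W$ both sides are metaplectic operators associated with the
symplectic matrix
$\left(\begin{smallmatrix}Y_-&Y_+\\Y_-'&Y_+'\end{smallmatrix}\right)$, and so
they agree up to a unimodular constant.

Rotating both bases, we may assume that the first coordinate vector $\mathbf e$
is the real part of an eigenvector of $Q^T$. After rescaling the metric we then
have $|(Q^T)^l\mathbf e|\asymp e^{lp}$. Put $s(t)=\Theta_{11}(t)$, and fix a
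compact interval $I_0\subset(0,p)$ on which $Y_-$ is invertible. By
\eqref{Theta}, the function $e^{-2lp}s(t)$ is bounded on $I_0+lp$ and its
derivative is comparable to $1$, uniformly in $l$. So each $I_0+lp$ contains an
interval of fixed length on which $|s|\asymp s'\asymp e^{2t}$. Let $\mathcal T$
be the union of these intervals. The map $t\mapsto\log|s(t)|$ is uniformly
bi-Lipschitz on each of them, and has bounded multiplicity on $\mathcal T$.

Take $v_n$ from Lemma \ref{chain} with $\eps=N^{-2}$, and let $L$, $I_k$ and
$\cE$ be as before. By the previous paragraph, for large $b$ each of the sets
\[
I_k'=\{t\in I_k\cap\mathcal T:\ s(t)\in\Sigma_k'\}
\]
has measure at least $cL$. Let $\beta$ be a normalized Gaussian of very large
width in the last $m-1$ variables (omit it if $m=1$), and put
$u_n(t)=U(t)W(v_n\otimes\beta)$. As the width tends to infinity, Plancherel's
theorem gives
\[
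e^{-i\langle\Theta(t)D,D\rangle/2}(v_n\otimes\beta)
=(V(s(t))v_n)\otimes\beta+o(1)\quad\text{in }L^2,
\]
uniformly on $\bigcup I_k'$. By \eqref{gp} and \eqref{lens}, for $t\in I_k'$
there are a function $Z$ with $\|Z\|_2\ge1/2$ and a real function $\varphi$ on
$\R^m$ such that
\[
\|u_n(t)-\sigma_{k,n}Ze^{in\varphi}\|_2\le2N^{-2},\qquad n=1,\dots,N.
\]
Define $F_0$ by \eqref{F0}. By \eqref{hilbert},
$\|\Pi_\cE^*F_0(t,\cdot)\|_2\ge c\log N-C/N$ for these $t$. Hence, for large
$N$,
\[
\|\Pi_\cE^*F_0\|_2\ge c(NL)^{1/2}\log N,\qquad\|F_0\|_2\le C(NL)^{1/2}.
\]
This contradicts \eqref{strong} and proves Theorem \ref{second}. \qed

\end{document}
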